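\documentclass[12pt,a4paper]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,dsfont}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\Airy}{\mathcal{A}}
\newcommand{\DFS}{\mathcal{D}}
\newcommand{\Br}{\mathbf{P}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\HS}{\mathrm{HS}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}[section]
\newtheorem{claim}{Claim}

\title{Brownian lines under geometric area tilts:\\ the limit \(\lambda\downarrow1\)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let \(X^1>X^2>\dots>0\) be the stationary ensemble of non-intersecting Brownian lines in which the area below \(X^i\) is penalised at rate \(\lambda^{i-1}\), with \(\lambda>1\). Caputo, Ioffe and Wachtel, who introduced this model, left its scaling limit as \(\lambda\downarrow1\) as an open problem. We prove that \(X^i(t)-c_*(\lambda-1)^{-2/3}\), with \(c_*=2\pi^{5/3}3^{-5/6}\), converges to the Airy line ensemble, jointly in \(i\) and \(t\) and together with all moments. We also find the limit shape of the whole stack of lines, and show that the expected distances from the lines to their predicted positions add up to at most \((\lambda-1)^{-2/3-o(1)}\).

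The model is not known to be exactly solvable for any \(\lambda>1\). We tilt it along its limit shape and sum by parts, which leaves free fermions in an external potential and a small non-negative remainder.
\end{abstract}

\section{Introduction and main results}

Brownian paths conditioned not to collide are a classical source of non-Gaussian fluctuations. In the solvable examples, the outermost paths of a large family converge to the Airy line ensemble, introduced by Pr\"ahofer and Spohn~\cite{PS} and constructed as a Gibbs measure by Corwin and Hammond~\cite{CH}. The same limit is expected at the edge of many systems for which no formula is available; see~\cite{AH} for a discussion.

We study here one such system. It consists of ordered Brownian lines above a hard wall, and the \(i\)-th line from the top pays \(\lambda^{i-1}\) times the area below it. Caputo, Ioffe and Wachtel~\cite{CIW1,CIW2} proposed it as a model for the level lines of a low-temperature Solid-On-Solid surface above a wall. When \(\lambda=1\), the system is determinantal and well understood:
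\begin{itemize}
\item A single line is the Ferrari--Spohn diffusion~\cite{FSp}, and \(n\) lines form the Dyson Ferrari--Spohn diffusion of Ioffe, Velenik and Wachtel~\cite{IVW}.
\item As \(n\to\infty\), the top line escapes to a height of order \(n^{2/3}\). After centring, it converges to the Airy\(_2\) process~\cite{FSh}, and the whole family converges to the Airy line ensemble~\cite{DS}.
\end{itemize}
When \(\lambda>1\), the determinantal structure is lost and the picture is different:
\begin{itemize}
\item The lines remain confined as \(n\to\infty\), and there is a stationary ensemble with infinitely many lines~\cite{CIW1,CIW2}. Its uniqueness, mixing and tails were studied in~\cite{DLZ,CG}, and the non-stationary Gibbs states were classified in~\cite{BCG}.
\item For large \(\lambda\), Ganguly and Winstein~\cite{GW} proved that correlations decay exponentially in time. For the Airy line ensemble, they decay like \(t^{-2}\).
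\end{itemize}

How the two regimes are joined, that is, what the infinite ensemble looks like as \(\lambda\downarrow1\), is one of the open problems listed in~\cite[Section~3.5.2]{CIW2}. We know of no earlier limit theorem in this regime. The results for \(\lambda=1\) do not apply directly: the height of the top line is determined by about \((\lambda-1)^{-1}\) lines, over which the tilt changes by a factor of order one. We show that
\begin{itemize}
\item these lines sit at heights of order \((\lambda-1)^{-2/3}\), along an explicit profile;
\item the top line is at height \(c_*(\lambda-1)^{-2/3}+O(1)\), with \(c_*=2\pi^{5/3}3^{-5/6}\approx5.395\);
\item the \(O(1)\) term is given by the Airy line ensemble, with no further shift.
\end{itemize}

Our method is related to the way Ott and Velenik~\cite{OV} treat a random walk above a concave floor. They tilt each increment by the parameter conjugate to the local slope of the floor, and then sum by parts. What remains is a walk above a flat floor in an external potential. The relation appears in two directions.

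The first is an analogy across the stack. The role of the walk is played by the number \(\nu(y)\) of lines above height \(y\). The area penalty is the integral of a convex function of \(\nu(y)\). We replace this function by its tangent at the predicted value of \(\nu(y)\) and sum by parts. The tilts, which depended on the rank of a line, become a single external potential, so the lines become free fermions. The error is non-negative, and this sign is what allows us to locate the lines. The second direction is time. There, the Gaussian case of the identity of~\cite{OV} trades a parabolic floor for a change of tilt. This lets us pass information from deep lines to higher ones.

Several other ingredients are borrowed. Linearising a convex interaction is a standard step in Thomas--Fermi and Hartree theory~\cite{Lieb}. Parabolic envelopes of a random floor were used in~\cite{CIW1,CIW2}. Locating one deep line and then trapping the lines above it between two solvable ensembles is a strategy of Aggarwal and Huang~\cite{AH2}. We do not use their characterisation theorem~\cite{AH}, which determines the limit only up to a shift.

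\subsection{Notations and main objects}

Let \(\bbA_n=\{x\in\R^n: x_1>\dots>x_n>0\}\) and \(w\in(0,\infty)^n\). Let \(\psi_w>0\) be the \(L^2\)-normalised ground state of
\[
H_w=-\tfrac12\Delta+\sum_{i=1}^n w_ix_i
\]
on \(\bbA_n\), with Dirichlet boundary conditions. The \emph{stationary ensemble with tilts \(w\)}, denoted \(Y_w\), is the stationary reversible diffusion with generator \(\frac12\Delta+\nabla\log\psi_w\cdot\nabla\). Its invariant density is \(\psi_w^2\).

We write \(X_n=(X_n^1,\dots,X_n^n)\) for \(Y_w\) when \(w_i=\lambda^{i-1}\). For \(\lambda>1\), \(X_n\) converges in law as \(n\to\infty\) to a stationary ensemble \(X=X_\infty\), the \emph{\(\lambda\)-tilted line ensemble}; see~\cite{CIW2} and~\cite[Section~2.2]{CG}. Convergence of ensembles always refers to uniform convergence on compact subsets of \(\N\times\R\).

Given \(T>0\), a continuous function \(f\), and ordered boundary values \(x,y\) above \(f(-T),f(T)\), let \(\Br_T^{x,y}(f,w)\) be the law of independent standard Brownian bridges \(B^1,\dots,B^n\) from \(x\) to \(y\) on \([-T,T]\), reweighted by
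\[
\mathds{1}_{\{B^1>\dots>B^n>f\}}\exp\Bigl(-\sum_{i=1}^n w_i\int_{-T}^TB^i(t)\,dt\Bigr).
\]
We use the following standard properties, for which we refer to~\cite{CIW1,CIW2} and~\cite[Section~2]{CG}. The symbol \(\preccurlyeq\) denotes stochastic domination.
\begin{itemize}
\item[(P1)] \emph{Gibbs property.} In \(Y_w\) or in \(X\), condition on the lines of index larger than \(\ell\), and on the top \(\ell\) lines outside \((-T,T)\). The top \(\ell\) lines on \([-T,T]\) then have law \(\Br_T^{x,y}(f,(w_1,\dots,w_\ell))\). Here \(x,y\) are their values at \(-T,T\), and \(f\) is line \(\ell+1\), or \(0\) if there is no such line.
\item[(P2)] \emph{Monotonicity.} \(\Br_T^{x,y}(f,w)\) is stochastically increasing in \(x,y,f\) and decreasing in \(w\).
\item[(P3)] \emph{Scaling.} For \(a>0\), \(Y_{aw}\) has the law of \(a^{-1/3}Y_w(a^{2/3}\,\cdot)\).
\item[(P4)] For \(k<n\le\infty\), \(X_n^{k+1}(0)\preccurlyeq\lambda^{-k/3}X_n^1(0)\). (Remove the top \(k\) lines, add \(k\) lines at the bottom, and rescale.)
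\end{itemize}

Let \(\Airy=(\Airy^1,\Airy^2,\dots)\) be the stationary Airy line ensemble, whose top line is the Airy\(_2\) process. Let \(\DFS_n\) be the stationary ensemble of \(n\) lines with all tilts equal to \(1\). The theorem of Dimitrov and Serio~\cite{DS}, transported to our normalisation by (P3), states that, as \(n\to\infty\),
\begin{equation}\label{eq:DS}
\bigl(\DFS_n^i(t)-c_1n^{2/3}\bigr)_{i,t}\Longrightarrow\bigl(2^{-1/3}\Airy^i(2^{-1/3}t)\bigr)_{i,t},
\qquad c_1=(9\pi^2/8)^{1/3}.
\end{equation}

Throughout, \(N=1/\log\lambda\), and \(N\) is assumed to be large. The letters \(c,C\) denote positive absolute constants that may change from line to line. For real \(u\ge0\), set
\begin{equation}\label{eq:profile}
W(u)=\frac{\lambda^u-1}{\lambda-1},\qquad
\rho(u)=\Bigl(\frac{3W(u)}{\pi^2}\Bigr)^{1/3},\qquad
\gamma(u)=\int_u^\infty\frac{dv}{\rho(v)},
\end{equation}
and \(\gamma_n(u)=\gamma(u)-\gamma(n)\). For integer \(k\), \(W(k)\) is the total tilt of the top \(k\) lines. Free fermions at density \(\rho\) exert a pressure \(\pi^2\rho^3/3\). So \(\rho(k)\) is the density that balances this load, and \(\gamma(k)\) is the predicted position of \(X^{k+1}\). A change of variables gives
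\begin{equation}\label{eq:Gamma}
\gamma(u)=(\lambda-1)^{1/3}N\,\Gamma(u/N),\qquad
\Gamma(s)=\Bigl(\frac{\pi^2}{3}\Bigr)^{1/3}\int_s^\infty\frac{dv}{(e^v-1)^{1/3}}.
\end{equation}
Since \(\int_0^\infty(e^v-1)^{-1/3}dv=2\pi/\sqrt3\), we have \(\Gamma(0)=c_*\), and
\begin{equation}\label{eq:gamma0}
\gamma(0)=c_*(\lambda-1)^{-2/3}+O(N^{-1/3}).
\end{equation}
Finally, \(\frac12\le W'(0)\le1\), \(W(u)\ge u/2\) and \(W(u+k)\ge\lambda^kW(u)\). Hence
\begin{equation}\label{eq:gammabounds}
\gamma_n(0)\le C(n\wedge N)^{2/3},\qquad \gamma(k)\le CN^{2/3}\lambda^{-k/3}.
\end{equation}

\subsection{Results}

\subsubsection{The top of the stack}

The main result identifies the position and the fluctuations of the highest lines.

\begin{theorem}\label{thm:Airy}
Let \(c_*=2\pi^{5/3}3^{-5/6}\). As \(\lambda\downarrow1\),
\[
\bigl(X^i(t)-c_*(\lambda-1)^{-2/3}\bigr)_{i\ge1,\,t\in\R}
\Longrightarrow
\bigl(2^{-1/3}\Airy^i(2^{-1/3}t)\bigr)_{i\ge1,\,t\in\R}.
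\]
All joint moments of finitely many values converge as well. In particular,
\[
E\bigl(X^1(0)\bigr)=c_*(\lambda-1)^{-2/3}+2^{-1/3}E\bigl(\Airy^1(0)\bigr)+o(1),
\]
where \(\Airy^1(0)\) has the GUE Tracy--Widom law.
\end{theorem}
\begin{proof}
See Section~\ref{sec:proofAiry}. Theorem~\ref{thm:shape} below provides one line of index about \(N^{17/30}\) whose position is known up to \(o(1)\). The lines above it are then compared with two ensembles with equal tilts.
\end{proof}

\begin{remark}
The ensemble with tilts \(a\lambda^{i-1}\) reduces to the case \(a=1\) by (P3). The theorem also shows that \(\Cov(X^1(0),X^1(t))\) converges to a function that decays like \(t^{-2}\). Thus no exponential bound of the type proved in~\cite{GW} can hold uniformly as \(\lambda\downarrow1\), as those authors expected.
\end{remark}

\subsubsection{Limit shape and rigidity}

The second result concerns all the lines at once.

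\begin{theorem}\label{thm:shape}
For every \(\delta>0\), there is \(N_0\) such that, for \(N\ge N_0\),
\begin{equation}\label{eq:rigidity}
\sum_{k\ge0}E\bigl|X^{k+1}(0)-\gamma(k)\bigr|\le N^{2/3+\delta}.
\end{equation}
In particular, for every \(s>0\), \(N^{-2/3}X^{\lceil sN\rceil}(0)\to\Gamma(s)\) in \(L^1\) as \(\lambda\downarrow1\).
\end{theorem}
\begin{proof}
The bound~\eqref{eq:rigidity} is proved in Section~\ref{sec:proofshape}, from Lemmas~\ref{lem:finite} and~\ref{lem:transfer}. For the second assertion, fix \(\eta\in(0,s)\). The line of index \(\lceil sN\rceil\) lies between the average of the \(\lfloor\eta N\rfloor\) lines just above it and the average of the \(\lfloor\eta N\rfloor\) lines just below it. By~\eqref{eq:rigidity} and~\eqref{eq:Gamma}, these averages, divided by \(N^{2/3}\), converge in \(L^1\) to constants in \([\Gamma(s+\eta),\Gamma(s-\eta)]\). Now let \(\eta\downarrow0\).
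\end{proof}

\begin{remark}
The spacings \(\gamma(k)-\gamma(k+1)\) add up to \(\gamma(0)\sim c_*N^{2/3}\). So~\eqref{eq:rigidity} says that, on average, a line is within \(O(N^\delta)\) spacings of its predicted position.
\end{remark}

\subsection{Open problems}

\begin{itemize}
\item Near the line of index \(sN\), at the scale of one spacing, we expect the extended sine process. Our estimates lose a factor \(N^\delta\) at that scale, so they do not prove this.
\item The remainder that we discard in Section~\ref{sec:linear} should matter for the macroscopic fluctuations of the counting function. It would be interesting to identify their limit.
\item We use free fermions and Cameron--Martin shifts, and both are tied to Brownian lines. The analogue of Theorem~\ref{thm:Airy} for general random walks needs a substitute for them.
\end{itemize}

\section{Linearisation and free fermions in a potential}
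\label{sec:linear}

This section deals with finitely many lines above a flat wall. Time plays no role in it, since only the ground state is involved.

\subsection{Output of the section}

\begin{lemma}\label{lem:finite}
For \(N\) large enough, \(N^{1/2}\le n\le10N\log N\) and \(0\le k_0<n\),
\[
\sum_{k=k_0}^{n-1}E\bigl|X_n^{k+1}(0)-\gamma_n(k)\bigr|
\le C\lambda^{n-k_0}(n\wedge N)^{2/3}\log^2N.
\]
\end{lemma}

\begin{remark}
Because of the factor \(\lambda^{n-k_0}\), the lemma is useful only for the lowest lines of a large system, and one cannot let \(n\to\infty\) in it. This is why Section~\ref{sec:proofs} proceeds in stages, from the bottom up.
\end{remark}

For the rest of the section, \(n\) is fixed as in the lemma and \(b=\gamma_n(0)\).

\subsection{Tangent tilt and effective potential}

For \(x\in\bbA_n\) and \(y\ge0\), let \(\nu(y)=\#\{i:x_i>y\}\). Its predicted value \(m(y)\in[0,n]\) is defined by \(\gamma_n(m(y))=y\) for \(y\le b\), and by \(m(y)=0\) for \(y\ge b\). Introduce
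\begin{gather*}
U(y)=\int_0^yW'(m(s))\,ds,\qquad \mu=U(b),\\
r(y)=W(\nu(y))-W(m(y))-W'(m(y))\bigl(\nu(y)-m(y)\bigr),\qquad
R(x)=\int_0^\infty r(y)\,dy.
\end{gather*}
By Taylor's formula and the convexity of \(W\),
\begin{equation}\label{eq:Taylor}
r(y)=\int_{m(y)}^{\nu(y)}(\nu(y)-u)W''(u)\,du\ge0.
\end{equation}
The function \(U\) is \(C^1\), with \(\frac12\le U'\le\lambda^n\le N^{10}\). In particular \(\mu\le N^{11}\).

\begin{claim}\label{claim:potential}
There is a constant \(K\) such that, for all \(x\in\bbA_n\),
\begin{equation}\label{eq:decomp}
\sum_{i=1}^n\lambda^{i-1}x_i=K+\sum_{i=1}^nU(x_i)+R(x).
\end{equation}
Moreover, for all \(y\ge0\),
\begin{equation}\label{eq:selfconsistent}
\frac1\pi\int_y^\infty\sqrt{2(\mu-U(s))_+}\,ds=m(y).
\end{equation}
\end{claim}
\begin{proof}
We have \(x_i>y\) if and only if \(\nu(y)\ge i\). So the left-hand side of~\eqref{eq:decomp} equals \(\int_0^\infty W(\nu(y))\,dy\). Summation by parts gives
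\[
\int_0^\infty W'(m(y))\,\nu(y)\,dy=\sum_{i=1}^nU(x_i).
\]
This proves~\eqref{eq:decomp}, with \(K=\int_0^b\bigl(W(m)-mW'(m)\bigr)dy\).

For \(y\le b\), substitute \(s=\gamma_n(u)\) and use \(W=\pi^2\rho^3/3\):
\[
\mu-U(y)=\int_0^{m(y)}\frac{W'(u)}{\rho(u)}\,du=\tfrac12\pi^2\rho(m(y))^2.
\]
The left-hand side of~\eqref{eq:selfconsistent} is thus \(\int_y^b\rho(m(s))\,ds=m(y)\). For \(y\ge b\), both sides vanish.
\end{proof}

Let \(h=-\frac12\frac{d^2}{dy^2}+U\) on \((0,\infty)\), with a Dirichlet condition at \(0\). Denote its eigenvalues by \(e_1<e_2<\cdots\) and its normalised eigenfunctions by \(\varphi_1,\varphi_2,\dots\). The function \(\Omega(x)=\det(\varphi_j(x_i))_{i,j\le n}\) has norm one in \(L^2(\bbA_n)\). We write \(E_\Omega\) for the expectation under the density \(\Omega^2\).

\begin{claim}\label{claim:variational}
One has
\[
E\bigl(R(X_n(0))\bigr)\le\tfrac12W''(n)\int_0^\infty E_\Omega\bigl((\nu(y)-m(y))^2\bigr)\,dy.
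\]
\end{claim}
\begin{proof}
Let \(H^0=-\frac12\Delta+\sum_iU(x_i)\) on \(\bbA_n\), with Dirichlet boundary conditions. Extending functions antisymmetrically shows that the bottom of its spectrum is \(e_1+\dots+e_n\), attained at \(\Omega\). Let \(w_i=\lambda^{i-1}\) and \(\psi=\psi_w\). By~\eqref{eq:decomp}, \(H_w=K+H^0+R\). As \(\psi\) minimises \(H_w\) and \(\Omega\) minimises \(H^0\),
\[
\langle\psi,H^0\psi\rangle+\langle\psi,R\psi\rangle
\le\langle\Omega,H^0\Omega\rangle+\langle\Omega,R\Omega\rangle
\le\langle\psi,H^0\psi\rangle+\langle\Omega,R\Omega\rangle.
\]
Hence \(E(R(X_n(0)))\le E_\Omega(R)\). Now use~\eqref{eq:Taylor}, together with \(\nu,m\le n\) and the fact that \(W''\) is increasing.
\end{proof}

The remainder also controls the positions of the lines.

\begin{claim}\label{claim:positions}
For \(x\in\bbA_n\) and \(0\le k_0<n\),
\[
\sum_{k=k_0}^{n-1}|x_{k+1}-\gamma_n(k)|\le b+\frac{2R(x)}{W''(k_0)}.
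\]
\end{claim}
\begin{proof}
Let \(q=q(y)\) be the number of \(k\in\{k_0,\dots,n-1\}\) such that \(y\) lies strictly between \(x_{k+1}\) and \(\gamma_n(k)\). The left-hand side is \(\int_0^\infty q(y)\,dy\). Fix \(y\) with \(q\ge1\), and let \(k_1\ge k_0\) be the smallest index counted.

If \(\gamma_n(k)<y<x_{k+1}\), then \(m(y)\le k<\nu(y)\). If \(x_{k+1}<y<\gamma_n(k)\), then \(\nu(y)\le k<m(y)\). So all the indices counted are of the same type.

In the first case, \(m(y)\le k_1\) and \(\nu(y)\ge k_1+q\), and~\eqref{eq:Taylor} gives \(r(y)\ge\frac12W''(k_0)q^2\). In the second case, \(y<b\), \(\nu(y)\le k_1\) and \(m(y)\ge k_1+q-1\), so that \(r(y)\ge\frac12W''(k_0)(q-1)^2\). Since \(q\) is an integer, in both cases
\[
q(y)\le\mathds{1}_{\{y<b\}}+\frac{2r(y)}{W''(k_0)}.
\]
It remains to integrate over \(y\).
\end{proof}

\subsection{The counting function of the free fermions}

For \(y\ge0\) and \(e\in\R\), let \(M(y,e)\) be the number of eigenvalues at most \(e\) of \(-\frac12\frac{d^2}{ds^2}+U\) on \((y,\infty)\), with a Dirichlet condition at \(y\). By Lemma~\ref{lem:Weyl},
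\begin{equation}\label{eq:Weyl}
M(y,e)=\frac1\pi\int_y^\infty\sqrt{2(e-U(s))_+}\,ds+O(\log N),
\end{equation}
uniformly in \(y\ge0\) and \(e\le N^{12}\). When \(e\) increases from \(\mu\) to \(\mu+2N^{-3}\), the integral changes by at most \(2N^{-3/2}(b+1)\le1\). So, by~\eqref{eq:selfconsistent},
\begin{equation}\label{eq:count}
M(y,e)=m(y)+O(\log N)\qquad\text{for all }y\ge0,\ e\in[\mu,\mu+2N^{-3}].
\end{equation}

\begin{claim}\label{claim:pointwise}
For every \(y>0\), \(E_\Omega\bigl((\nu(y)-m(y))^2\bigr)\le C\log^2N\).
\end{claim}
\begin{proof}
Let \(\Pi\) be the orthogonal projection onto the span of \(\varphi_1,\dots,\varphi_n\), and let \(\chi\) be the multiplication by \(\mathds{1}_{(y,\infty)}\). Under \(\Omega^2\), the points are determinantal with kernel \(\Pi\). Therefore
\begin{equation}\label{eq:determinantal}
E_\Omega(\nu(y))=\Tr(\chi\Pi),\qquad
\Var_\Omega(\nu(y))=\|(1-\Pi)\chi\Pi\|_{\HS}^2\le\|[\chi,\Pi]\|_{\HS}^2.
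\end{equation}
We shall approximate \(\Pi\) in trace norm by a projection that commutes with \(\chi\).

Let \(\tilde h\) be the operator \(h\) with an additional Dirichlet condition at \(y\). It is the direct sum of an operator on \((0,y)\) and an operator on \((y,\infty)\), and \(\tilde h\ge h\ge0\) as quadratic forms. Set \(G=(h+1)^{-1}\) and \(\tilde G=(\tilde h+1)^{-1}\). The difference \(G-\tilde G\) has rank one, with kernel \(G(\cdot,y)G(y,\cdot)/G(y,y)\), and norm at most \(1\).

By~\eqref{eq:count}, each of \(h,\tilde h\) has at most \(N^2\) eigenvalues below \(\mu+2N^{-3}\). We can thus choose \(e\in[\mu,\mu+N^{-3}]\) at distance at least \(N^{-6}\) from both spectra. Then \(\tau=(e+1)^{-1}\) is at distance at least \(N^{-30}\) from the spectra of \(G\) and \(\tilde G\). Let \(\Pi_e\) and \(\tilde\Pi_e\) be the spectral projections of \(h\) and \(\tilde h\) on \((-\infty,e)\). They are also the spectral projections of \(G\) and \(\tilde G\) on \((\tau,\infty)\). The formula \(\operatorname{sign}(a)=\frac1\pi\,\mathrm{p.v.}\!\int_\R(a-is)^{-1}ds\) gives
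\[
\Pi_e-\tilde\Pi_e=\frac1{2\pi}\int_\R\Bigl((G-\tau-is)^{-1}-(\tilde G-\tau-is)^{-1}\Bigr)ds.
\]
By the resolvent identity, the integrand has rank at most one, so its trace norm equals its operator norm. This norm is at most \(\min(2N^{30},2|s|^{-1},s^{-2})\). It follows that \(\|\Pi_e-\tilde\Pi_e\|_1\le C\log N\).

Next, \(\|\Pi-\Pi_e\|_1=|n-M(0,e)|\le C\log N\), by~\eqref{eq:count} and \(m(0)=n\). Hence \(\|\Pi-\tilde\Pi_e\|_1\le C\log N\). The projection \(\tilde\Pi_e\) commutes with \(\chi\), and \(\Tr(\chi\tilde\Pi_e)=M(y,e)\). By~\eqref{eq:determinantal} and~\eqref{eq:count},
\[
|E_\Omega(\nu(y))-m(y)|\le C\log N,\qquad
\Var_\Omega(\nu(y))\le\|[\chi,\Pi-\tilde\Pi_e]\|_{\HS}^2\le C\log^2N.\qedhere
\]
\end{proof}

\begin{claim}\label{claim:integrated}
One has \(\displaystyle\int_0^\infty E_\Omega\bigl((\nu(y)-m(y))^2\bigr)\,dy\le C(n\wedge N)^{2/3}\log^2N\).
\end{claim}
\begin{proof}
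On \([b,\infty)\), \(U\) is affine with slope in \([\frac12,1]\). By~\eqref{eq:Weyl} and~\eqref{eq:selfconsistent},
\[
M(0,\mu+\log N)\ge n+c\log^{3/2}N-C\log N\ge n.
\]
So \(e_n\le\mu+\log N\). Let \(y_1=b+2\log N+1\) and \(j\le n\). On \([y_1,\infty)\), we have \(\varphi_j''=2(U-e_j)\varphi_j\) with \(2(U-e_j)\ge1\). A square-integrable solution of such an equation satisfies \(|\varphi_j(y+s)|\le e^{-s}|\varphi_j(y)|\) for \(y\ge y_1\) and \(s\ge0\). Therefore
\[
E_\Omega\bigl(\nu(y_1+s)^2\bigr)\le n\sum_{j\le n}\int_{y_1+s}^\infty\varphi_j^2\le n^2e^{-2s}.
\]
The range \(y\ge y_1+\log n\) thus contributes at most \(1\) to the integral. On the remaining range, use Claim~\ref{claim:pointwise}. Its length is at most \(b+C\log N\le C(n\wedge N)^{2/3}\), by~\eqref{eq:gammabounds} and \(n\ge N^{1/2}\).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:finite}]
Take the expectation in Claim~\ref{claim:positions}, then apply Claims~\ref{claim:variational} and~\ref{claim:integrated}. Conclude with \(W''(n)/W''(k_0)=\lambda^{n-k_0}\) and~\eqref{eq:gammabounds}.
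\end{proof}

\section{Proof of Theorems~\ref{thm:Airy} and~\ref{thm:shape}}
\label{sec:proofs}

We now return to the infinite ensemble, and write
\[
d_k=E\bigl|X^{k+1}(0)-\gamma(k)\bigr|,\qquad k\ge0.
\]
The top \(\ell\) lines of \(X\) live above the random floor \(X^{\ell+1}\). We show that this floor can be replaced by a flat one when \(d_\ell\) is small.

\subsection{Curved floors}

Let \(g\) be a quadratic polynomial, and let \(B\) have law \(\Br_T^{x,y}(0,w)\). Then
\begin{equation}\label{eq:CM}
g+B\quad\text{has law}\quad\Br_T^{\,x+g(-T),\,y+g(T)}(g,\,w+g''),
\end{equation}
where scalars are added to every coordinate. Indeed, by the Cameron--Martin formula, shifting a bridge by \(g\) multiplies its law by a constant times \(\exp(\int g'\,dB)\). After an integration by parts, this is a constant times \(\exp(-g''\int B\,dt)\). This is the Gaussian case of the reduction in~\cite{OV}.

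\begin{lemma}\label{lem:sandwich}
Let \(1\le\ell<n\le\infty\), \(\kappa>0\) and \(f=X_n^{\ell+1}\). Let \(\zeta\) be a \(\sigma(f)\)-measurable real random variable, and assume that
\[
Z=\sup_{t\in\R}\bigl(|f(t)-\zeta|-\tfrac12\kappa t^2\bigr)
\]
is almost surely finite. Set \(g^\pm(t)=\zeta\pm(Z+\frac12\kappa t^2)\). Let \(Y^\pm\) be stationary ensembles of \(\ell\) lines, independent of \(X_n\), whose tilts satisfy \(0<w_i^+\le\lambda^{i-1}-\kappa\) and \(w_i^-\ge\lambda^{i-1}+\kappa\). Then, for every bounded continuous increasing function \(F\) of finitely many values of \(\ell\) lines,
\[
E\bigl(F(g^-+Y^-)\bigr)\le E\bigl(F(X_n^1,\dots,X_n^\ell)\bigr)\le E\bigl(F(g^++Y^+)\bigr).
\]
\end{lemma}
\begin{proof}
Take \(T\) larger than the absolute values of the times involved in \(F\). Condition on the lines of \(X_n\) of index larger than \(\ell\), on its top \(\ell\) lines outside \((-T,T)\), and on the values of \(Y^+\) at \(-T\) and \(T\). This determines \(g^+\).

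By (P1), the top \(\ell\) lines of \(X_n\) are then bridges with floor \(f\) and tilts \(\lambda^{i-1}\). By (P1) and~\eqref{eq:CM}, the lines \(g^++Y^+\) are bridges with floor \(g^+\ge f\) and tilts \(w_i^++\kappa\le\lambda^{i-1}\). Their boundary values are above those of \(X_n\) on the event
\[
\{X_n^1(-T)\le g^+(-T),\ X_n^1(T)\le g^+(T)\}.
\]
On this event, (P2) gives the upper bound for the conditional expectations. The probability of the event tends to \(1\) as \(T\to\infty\), because \(X_n\) is stationary and \(g^+(\pm T)\to\infty\).

The lower bound is proved in the same way. The lines \(g^-+Y^-\) have floor \(g^-\le f\) and tilts \(w_i^--\kappa\ge\lambda^{i-1}\). With probability tending to \(1\), they are all negative at times \(-T\) and \(T\), hence below \(X_n\) there.
\end{proof}

By truncation, the lemma also applies to the positive and negative parts of a single value. A first consequence is a rough bound on the heights, obtained by the recursion of~\cite{CIW1}.

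\begin{lemma}\label{lem:rough}
For \(0\le k<n\le\infty\), \(E(X_n^{k+1}(0))\le CN\lambda^{-k/3}\). In particular, \(d_k\le CN\lambda^{-k/3}\).
\end{lemma}
\begin{proof}
The case \(n=1\) is clear. Let \(2\le n<\infty\), and apply Lemma~\ref{lem:sandwich} with \(\ell=1\), \(\kappa=w_1^+=\frac12\) and \(\zeta=f(0)\). With \(S_j=\sup_{|t|\le j}|f(t)-f(0)|\), Lemma~\ref{lem:classical}(b) gives
\[
E(Z)\le E(S_1)+\sum_{j\ge2}E\Bigl(\bigl(S_j-\tfrac14(j-1)^2\bigr)_+\Bigr)
\le C+C\sum_{j\ge2}\frac{E(S_j^4)}{(j-1)^6}\le C.
\]
Together with (P4), this yields
\[
E(X_n^1(0))\le E(X_n^2(0))+C\le\lambda^{-1/3}E(X_n^1(0))+C.
\]
The left-hand side is finite, since \(\psi_w\) has finite energy. It is therefore at most \(C/(1-\lambda^{-1/3})\le CN\). This bound passes to \(n=\infty\) by Fatou's lemma. The other lines are handled by (P4), and the bound on \(d_k\) follows from~\eqref{eq:gammabounds}.
\end{proof}

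\subsection{From one line to the lines above it}

From now on, \(\kappa=N^{-10}\). We apply Lemma~\ref{lem:sandwich} with \(n=\infty\) and \(\zeta=\gamma(\ell)\), and denote the corresponding variable \(Z\) by \(Z_\ell\).

\begin{lemma}\label{lem:transfer}
Let \(\ell\ge1\) be such that \(d_\ell\le1\). Then
\begin{equation}\label{eq:envelope}
E(Z_\ell)\le C(d_\ell+N^{-10})\log N,
\end{equation}
and, for \(0\le k<\ell\),
\begin{equation}\label{eq:transfer}
d_k\le E\bigl|X_\ell^{k+1}(0)-\gamma_\ell(k)\bigr|+C(d_\ell+N^{-9})\log N.
\end{equation}
\end{lemma}
\begin{proof}
\textbf{We first prove~\eqref{eq:envelope}.} Let \(\tau=N^{-20}\) and \(p=\log N\). For \(j\in\mathbb{Z}\), let \(\xi_j\) be the supremum of \(|X^{\ell+1}-\gamma(\ell)|\) over \([j\tau,(j+1)\tau]\). By stationarity and Lemma~\ref{lem:classical},
\[
\|\xi_j\|_p\le\Lambda:=C(d_\ell+N^{-10})\log N.
\]
Let \(J=N^{60}\). For \(|j|>J\) and \(t\in[j\tau,(j+1)\tau]\), we have \(\frac12\kappa t^2\ge\frac18j^2N^{-50}\). Using \((\xi-a)_+\le\xi^2/a\), we obtain
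\[
E(Z_\ell)\le E\Bigl(\max_{|j|\le J}\xi_j\Bigr)+\sum_{|j|>J}\frac{8N^{50}E(\xi_j^2)}{j^2}
\le(2J+1)^{1/p}\Lambda+CN^{-10}\Lambda^2.
\]
This is at most \(C\Lambda\), because \((2J+1)^{1/p}\le C\) and \(\Lambda\le C\log N\).

\medskip
\textbf{We now prove~\eqref{eq:transfer}.} Take \(w_i^\pm=(1\mp\kappa)\lambda^{i-1}\) in Lemma~\ref{lem:sandwich}. By (P3), \(Y^\pm(0)\) has the law of \((1\mp\kappa)^{-1/3}X_\ell(0)\), and \(|(1\mp\kappa)^{-1/3}-1|\le\kappa\). Since \(\gamma(k)=\gamma(\ell)+\gamma_\ell(k)\), the lemma gives, for both signs,
\[
E\Bigl(\bigl(X^{k+1}(0)-\gamma(k)\bigr)_\pm\Bigr)
\le E\Bigl(\bigl(X_\ell^{k+1}(0)-\gamma_\ell(k)\bigr)_\pm\Bigr)+E(Z_\ell)+\kappa E\bigl(X_\ell^{k+1}(0)\bigr).
\]
Add these two inequalities, and use~\eqref{eq:envelope} and Lemma~\ref{lem:rough}.
\end{proof}

Lemmas~\ref{lem:finite} and~\ref{lem:transfer} combine as follows. Suppose that \(N^{1/2}\le\ell\le10N\log N\) and \(d_\ell\le1\). Then, for every non-empty \(I\subset\{0,\dots,\ell-1\}\),
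\begin{equation}\label{eq:step}
\sum_{k\in I}d_k\le C\lambda^{\ell-\min I}(\ell\wedge N)^{2/3}\log^2N+C|I|\,(d_\ell+N^{-9})\log N.
\end{equation}

\subsection{Proof of Theorem~\ref{thm:shape}}
\label{sec:proofshape}

Fix \(\delta\in(0,\frac1{10})\). We prove~\eqref{eq:rigidity} with \(4\delta\) in place of \(\delta\), for \(N\) large enough in terms of \(\delta\).

Let \(\ell_0=\lceil9N\log N\rceil\). By Lemma~\ref{lem:rough},
\begin{equation}\label{eq:deep}
d_{\ell_0}\le CN^{-2},\qquad\sum_{k\ge\ell_0}d_k\le CN^{-1}.
\end{equation}
Let \(L=\lfloor\delta N\log N\rfloor\), so that \(L\ge N\) and \(\lambda^L\le N^\delta\). As long as \(\ell_j>3L\), let \(\ell_{j+1}\) be an index minimising \(d_k\) over
\[
I_j=\{\ell_j-2L,\dots,\ell_j-L-1\}.
\]
The construction stops after \(J\le10/\delta\) steps, at an index \(\ell_J\in(L,3L]\).

If \(d_{\ell_j}\le1\), then~\eqref{eq:step}, with \(\ell=\ell_j\) and \(I=I_j\), gives
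\[
d_{\ell_{j+1}}\le\frac1L\sum_{k\in I_j}d_k\le CN^{-1/3+2\delta}\log^2N+C(d_{\ell_j}+N^{-9})\log N.
\]
Each step costs a factor \(C\log N\), but the number of steps does not depend on \(N\). By induction,
\[
d_{\ell_j}\le N^{-1/3+2\delta}(C\log N)^{j+2}\le N^{-1/3+3\delta}\le1,\qquad 0\le j\le J.
\]

Set \(\ell_{J+1}=0\). For \(0\le j\le J\), apply~\eqref{eq:step} again, with \(\ell=\ell_j\) and \(I=\{\ell_{j+1},\dots,\ell_j-1\}\). As \(|I|\le3L\), we get
\[
\sum_{k=\ell_{j+1}}^{\ell_j-1}d_k\le CN^{2/3+3\delta}\log^2N.
\]
Summing over \(j\) and adding~\eqref{eq:deep} gives \(\sum_kd_k\le N^{2/3+4\delta}\).\qed

\subsection{Proof of Theorem~\ref{thm:Airy}}
\label{sec:proofAiry}

By~\eqref{eq:gamma0}, we may centre the lines at \(\gamma(0)\).

\medskip
\textbf{We first locate a line close to the top.} By~\eqref{eq:rigidity} with \(\delta=\frac1{30}\), there is an integer \(\ell'\in[N^{4/5},2N^{4/5}]\) with \(d_{\ell'}\le CN^{-1/10}\). Apply~\eqref{eq:step} to \(\ell'\), with \(I\) the set of integers in \([N^{17/30},2N^{17/30}]\). Since \(\lambda^{\ell'}\le C\) and \((\ell')^{2/3}\le CN^{16/30}\), some \(\ell\in I\) satisfies \(d_\ell\le CN^{-1/30}\log^2N\). For this \(\ell\), using~\eqref{eq:envelope},
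\begin{equation}\label{eq:goodline}
\ell\to\infty,\qquad\frac{\ell^{5/3}}{N}\le CN^{-1/18}\to0,\qquad E(Z_\ell)\to0.
\end{equation}
For \(u\le\ell\), we have \(W(u)=u(1+O(\ell/N))\). Hence, with \(c_1\) as in~\eqref{eq:DS},
\begin{equation}\label{eq:centering}
\gamma(0)-\gamma(\ell)=\bigl(1+O(\ell/N)\bigr)\int_0^\ell\Bigl(\frac{\pi^2}{3u}\Bigr)^{1/3}du=c_1\ell^{2/3}+o(1).
\end{equation}

\medskip
\textbf{We then compare with equal tilts.} Apply Lemma~\ref{lem:sandwich} with the constant tilts \(w_i^+=a_+=1-\kappa\) and \(w_i^-=a_-=\lambda^\ell+\kappa\). Both are \(1+O(\ell/N)\), so that \(a_\pm^{-1/3}c_1\ell^{2/3}=c_1\ell^{2/3}+o(1)\) by~\eqref{eq:goodline}. By (P3) and~\eqref{eq:centering}, the two bounding ensembles \(g^\pm+Y^\pm-\gamma(0)\) can be written as
\[
a_\pm^{-1/3}\Bigl(\DFS_\ell^i\bigl(a_\pm^{2/3}t\bigr)-c_1\ell^{2/3}\Bigr)\pm\bigl(Z_\ell+\tfrac12\kappa t^2\bigr)+o(1).
\]
By~\eqref{eq:DS} and~\eqref{eq:goodline}, both converge in law to \((2^{-1/3}\Airy^i(2^{-1/3}t))_{i,t}\). Therefore \(E(F(X-\gamma(0)))\) converges to the corresponding expectation for every bounded continuous increasing function \(F\) of finitely many values. Such functions approximate the indicators of upper orthants. So the finite-dimensional distributions converge.

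\medskip
\textbf{It remains to prove tightness and convergence of moments.} By Lemma~\ref{lem:classical}(b), \(E((X^i(t)-X^i(s))^4)\le C|t-s|^2\), uniformly in \(i\) and \(\lambda\). As \(X^i(0)-\gamma(0)\) is tight, Kolmogorov's criterion gives the tightness of each centred line, hence of the ensemble. Finally, tightness and Lemma~\ref{lem:classical}(a) show that \(X^i(t)-\gamma(0)\) is bounded in every \(L^p\) as \(\lambda\downarrow1\). This gives the convergence of joint moments.\qed

\appendix

\section{Classical estimates}

\subsection{Tails and increments of a line}

\begin{lemma}\label{lem:classical}
Let \(1\le i\le n\le\infty\), with \(i\) finite, and let \(p\ge1\).
\begin{itemize}
\item[(a)] If \(P(|X_n^i(0)-z|\le a)\ge\frac23\), then \(\|X_n^i(0)-z\|_p\le Cpa\). In particular, \(\|X_n^i(0)-z\|_p\le Cp\,E|X_n^i(0)-z|\) for all \(z\in\R\).
\item[(b)] For \(\tau>0\), \(\bigl\|\sup_{0\le t\le\tau}|X_n^i(t)-X_n^i(0)|\bigr\|_p\le C\sqrt{p\tau}\).
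\end{itemize}
\end{lemma}
\begin{proof}
(a) The Dirichlet ground state for a convex potential on a convex domain is log-concave~\cite[Section~6]{BL}. Log-concavity is preserved by marginals and by weak limits, so \(\xi=X_n^i(0)-z\) has a log-concave law. Borell's lemma~\cite{Borell} states that, for such a variable, \(P(|\xi|\le a)\ge\frac23\) implies \(P(|\xi|>sa)\le2^{-(s+1)/2}\) for all \(s\ge1\). This gives the first bound. The second follows by Markov's inequality.

(b) We use the forward--backward decomposition of Lyons and Zheng~\cite{LZ}. Let \(n<\infty\) and \(v=\partial_i\log\psi_w\). There is a standard Brownian motion \(\beta\) such that
\[
X_n^i(t)-X_n^i(0)=\beta(t)+\int_0^tv(X_n(s))\,ds.
\]
The reversed process \(X_n(\tau-\cdot)\) has the same law as \(X_n\). So there is another standard Brownian motion \(\hat\beta\) such that, for \(t\le\tau\),
\[
X_n^i(0)-X_n^i(t)=\hat\beta(\tau)-\hat\beta(\tau-t)+\int_0^tv(X_n(s))\,ds.
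\]
Subtracting removes the drift. The supremum in (b) is thus at most \(\frac12\sup_{[0,\tau]}|\beta|+\sup_{[0,\tau]}|\hat\beta|\), which gives the bound. The case \(n=\infty\) follows by Fatou's lemma.
\end{proof}

\subsection{Counting eigenvalues}

\begin{lemma}\label{lem:Weyl}
Let \(U\) be \(C^1\) on \([0,\infty)\), with \(U\ge0\) and \(U'\ge\frac12\). Let \(M(y,e)\) be the number of Dirichlet eigenvalues at most \(e\) of \(-\frac12\frac{d^2}{ds^2}+U\) on \((y,\infty)\). Then, for \(y\ge0\) and \(e\in\R\),
\[
\Bigl|M(y,e)-\frac1\pi\int_y^\infty\sqrt{2(e-U(s))_+}\,ds\Bigr|\le C\log(2+e_+).
\]
\end{lemma}
\begin{proof}
Let \(p=\sqrt{2(e-U)_+}\), which is non-increasing. Let \(u\) solve \(u''=2(U-e)u\) with \(u(y)=0\) and \(u'(y)=1\). By Sturm's oscillation theorem, \(M(y,e)\) differs by at most one from the number of zeros of \(u\) in \((y,\infty)\). Let \(y_1=\inf\{s\ge y:p(s)\le1\}\).

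On \([y,y_1]\), define the Pr\"ufer angle \(\theta\) continuously by \(\tan\theta=pu/u'\) and \(\theta(y)=0\). It satisfies
\[
\theta'=p+\frac{p'}{2p}\sin(2\theta).
\]
The zeros of \(u\) are the points where \(\theta\) crosses a multiple of \(\pi\), and all such crossings are upwards. Since \(p\) is monotone, the second term contributes at most \(\frac12\log(1\vee p(y))\) to \(\theta(y_1)\) in absolute value. The number of zeros in \((y,y_1]\) is therefore \(\frac1\pi\int_y^{y_1}p+O(\log(2+e_+))\).

On \([y_1,y_1+1]\), we have \(p\le1\). This interval contributes at most \(1\) to \(\int p\), and contains at most one zero of \(u\), by Sturm comparison. Beyond \(y_1+1\), we have \(U\ge e\), because \(U'\ge\frac12\). There \(p=0\), and \(u\) has at most one zero.
\end{proof}

\end{document}
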